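\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\OO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\ord}{\operatorname{ord}}
\begin{document}
\pagestyle{plain}

\title{Uniform Chow-stability of pluricanonical models\\
and asymptotics of their semistable limits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For every $n$-dimensional projective manifold with ample canonical bundle,
the $m$-canonical model is shown to be Chow-stable for all
$m\geq (n+2)^{10}$. Balanced metrics therefore exist from a level depending
only on the dimension. When such manifolds degenerate, their
Chow-semistable limits converge, as $m\to\infty$, to the stable limit of
Koll\'ar, Shepherd-Barron and Alexeev. Both results come from a global form
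of Lech's inequality, proved by means of the Frobenius morphism.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the level at which Chow-stability sets in, and
with the behavior of Chow-semistable limits as the level grows.

Let $M$ be a connected complex projective manifold of dimension $n\geq 1$,
polarized by an ample line bundle. By Zhang \cite{Zh}, Chow-stability at
level $m$, i.e., for the embedding by the $m$-th power of the polarization,
gives a balanced metric. Mabuchi \cite{Ma} extended this to stability
relative to a torus, and studied the resulting polybalanced metrics as
$m\to\infty$ with a view to the Yau-Tian-Donaldson conjecture. The uniform
version of that conjecture has now been proved by Trusiani \cite{Tr}, and a
counterexample to the original version was given by Liu \cite{Li}. These
results do not tell us for which $m$ the manifold is Chow-stable.

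This question goes back to the construction of moduli spaces, where the
polarization is $K_M$. Mumford \cite{Mu} showed that $m\geq 3$ suffices for
all curves of genus at least two. Gieseker \cite{Gi} proved stability for
surfaces when $m$ is large in terms of their numerical invariants, and
Viehweg \cite{V} constructed the moduli spaces in all dimensions by a
different linearization. Finally Donaldson \cite{D} obtained Chow-stability
in all dimensions from the K\"ahler-Einstein metric of Aubin and Yau, for
$m$ large in terms of the geometry of that metric. To our knowledge, no
bound independent of the volume $K_M^n$ has been known for any $n\geq 2$.
Put
$$
V_m:=H^0(M,mK_M),\qquad N_m:=\dim V_m,\qquad d(m):=m^nK_M^n .
$$
Our first result extends Mumford's theorem to all dimensions:

\medskip\noindent
{\bf Theorem A:}
{\em Let $M$ be an $n$-dimensional complex projective manifold with $K_M$
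ample. Then for every integer
$$
m\;\geq\;(n+2)^{10},
$$
the linear system $|mK_M|$ embeds $M$ in $\mathbb P^*(V_m)$ as a
Chow-stable subvariety.}

\medskip\noindent
{\bf Corollary B:}
{\em For $M$ and $m$ as in Theorem A, the class $c_1(K_M)_{\mathbb R}$
contains a K\"ahler metric whose $m$-th Bergman kernel is constant, i.e.,
a balanced metric of level $m$.}

\medskip
Thus a single level serves for all the infinitely many deformation types of
dimension $n$. We have not tried to optimize the exponent $10$. Smoothness
cannot be dropped, since a point of high multiplicity destabilizes at all
large levels \cite{Mu}.

For curves, Mumford also showed that the Chow-semistable limits are the
Deligne-Mumford stable curves once $m\geq 5$. This fails in higher
dimensions: Wang and Xu \cite{WX} found families of smooth surfaces whose
Chow-semistable limits never stabilize as $m$ grows. We shall see that the
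limits nevertheless converge.

By a {\it germ} we mean the local ring $R$ of a closed point on a smooth
curve. Let $\cM\to\operatorname{Spec}R$ be a {\it stable family} over a
complex germ, with smooth and geometrically connected generic fiber $M$.
This means that $\cM$ is normal, flat and projective over $R$, that the
pair $(\cM,\cM_0)$ is log canonical for the closed fiber $\cM_0$, and that
$\cK:=K_{\cM}$ is $\mathbb Q$-Cartier and ample. After a finite base
change, every family of canonically polarized manifolds over a punctured
curve has a unique such extension (see \cite{Ko}).

Let $m\cK$ be Cartier and very ample. Let $R\subset R'$ be an extension of
germs with ramification index $\varrho$, and let $\Lambda$ be an
$R'$-lattice in $V_m\otimes_RR'$. We call $\Lambda$ {\it semistable} if the
closure of $M$ in $\mathbb P^*(\Lambda)$ has a Chow-semistable cycle as its
closed fiber. For $m\geq (n+2)^{10}$, such lattices exist by Theorem A and
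semistable reduction \cite[Lemma 5.3]{Mu}. On a suitable blow-up of
$\cM\otimes R'$, the lattice $\Lambda$ generates a line bundle
$m(\cK-G)$, where $G$ is a $\mathbb Q$-divisor supported on the closed
fiber. Put
$$
a_i(\Lambda):=\frac{G\cdot\cK^{\,n-i}\cdot(\cK-G)^i}{\varrho\,K_M^n},
\qquad I(\Lambda):=a_n(\Lambda)-a_0(\Lambda)\;\geq\;0.
\leqno{(1.1)}
$$
Then $I(\Lambda)$ is Aubin's $I$-functional between the two non-Archimedean
metrics on $K_M$ defined by $\Lambda$ and by $\cM$. It defines the strong
topology on such metrics modulo constants (cf.~\cite{BFJ}).

\medskip\noindent
{\bf Theorem C:}
{\em For each $m\gg1$ with $m\cK$ Cartier, choose any semistable lattice
$\Lambda_m$, with associated data $\varrho_m$ and $G_m$. Then
$$
I(\Lambda_m)\;\to\;0\qquad\text{as } m\to\infty .
\leqno{(1.2)}
$$
Moreover, for every Cartier divisor $D$ supported on the closed fiber of a
blow-up of $\cM$ centered in $\cM_0$,
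$$
\varrho_m^{-1}\,D\cdot(\cK-G_m)^n\;\to\;D\cdot\cK^{\,n}.
\leqno{(1.3)}
$$}

Here (1.3) is the weak convergence of Monge-Amp\`ere measures on the
Berkovich space of $M$. It says that the components of the Chow-semistable
limit, weighted by their normalized degrees, converge to the components of
$\cM_0$, weighted by their volumes. Theorem C is a non-Archimedean
counterpart of Donaldson's convergence theorem for balanced metrics
\cite{D}. For totally degenerate abelian varieties, a result of this type
is due to Goto \cite{Go}.

\medskip
The proofs use no K\"ahler-Einstein metrics. Mumford \cite{Mu} deduced the
local stability of smooth points from Lech's inequality \cite{Le} between
colength and multiplicity. In characteristic $p$, this inequality is a
well-known consequence of the flatness of Frobenius and the inclusion
$\fa^{[q]}\subset\fa^q$ (see \cite{Hu}). We globalize this argument. The
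direct image of $\OO$ under Frobenius has slope about $K/2$, which is
exactly the second term in the Riemann-Roch formula. By comparing it with a
trivial bundle, and applying Frobenius once more to the cokernel, we obtain
a Lech inequality with this second term, and with a relative error
independent of the volume. This is Theorem D below, which holds for
arbitrary polarizations. For the canonical polarization, the second term has
a definite sign by the Hodge index theorem, as in the work of Odaka \cite{O}
and Wang-Xu \cite{WX} on K-stability. Our use of regularity for Frobenius
direct and inverse images follows Keeler \cite{Ke} and Arapura \cite{Ar}.

\section{Colengths and multiplicities}

In Sections 2--4, we work over an algebraically closed field $k$ of any
characteristic. Over a germ, the words ample and nef are meant in the
relative sense, and a cycle is {\it vertical} if it lies in the closed
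fiber. Line bundles are written both additively and multiplicatively, and
their pullbacks are denoted by the same letters. A sheaf is {\it acyclic} if
its higher cohomology vanishes. On a flat projective scheme over a germ with
$n$-dimensional fibers, cohomology vanishes in degrees $>n$, and we have the
following standard facts.

\smallskip\noindent
(F) If $A$ is ample, there is $j_0$ such that $jA+N$ is acyclic for all
$j\geq j_0$ and all nef line bundles $N$. This is Fujita's theorem \cite{Fu}
on the closed fiber, combined with Nakayama's lemma.

\smallskip\noindent
(Z) If $\Omega$ is a product of $n-1$ nef classes, then the form
$(D,D')\mapsto -D\cdot D'\cdot\Omega$ on vertical Cartier divisors is
positive semidefinite (Zariski's lemma).

\smallskip\noindent
If $N_1-N_2$ is a given vertical divisor, we use the notation
$$
N_1^j-N_2^j\;:=\;(N_1-N_2)\cdot\Sigma_{i=0}^{j-1}\,N_1^{\,i}\cdot N_2^{\,j-1-i}
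$$
for the resulting class of vertical cycles.

Let $R$ be a germ with uniformizer $t$. Let $Y$ be regular, flat and
projective over $R$, with smooth and geometrically connected generic fiber
of dimension $n\geq1$, and put $K:=K_Y$. Let $B$ and $L$ be ample and
globally generated line bundles on $Y$, and let $\theta$ be a rational number
with $0<\theta<1/(n+2)$. We assume:
$$
H^i(Y,B^{\,n+1-i})=0,\qquad i=1,\dots,n;
\leqno{(2.1)}
$$
$$
B\pm K,\quad \theta L-(n+1)B,\quad (n+2)B-\theta L\quad\text{are ample.}
\leqno{(2.2)}
$$
Let $d(L)$ be the degree of $L$ on the generic fiber.

Let $R\subset R'$ be an extension of germs whose ramification index
$\varrho$ is invertible in $k$. Let $t'$ be a uniformizer of $R'$, and put
$Y':=Y\otimes_RR'$. For Theorem A, only the case $R'=R$ is needed. For a
coherent sheaf $\cS$ on a projective $R'$-scheme, and an ideal
$\mathfrak b$ containing a power of $t$, define the {\it colength}
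$$
c(\cS,\mathfrak b):=\dim_k\,\operatorname{Im}
\{H^0(\cS)\to H^0(\cS/\mathfrak b\cS)\}.
$$
Fix an ideal $\fa\subset\OO_{Y'}$ containing a power of $t$ such that
$L\otimes\fa$ is globally generated. Let $\nu:W\to Y'$ be its blow-up, and
write $\fa\,\OO_W=\OO_W(-E)$. Then $P:=L-E$ is globally generated, and $L+P$
is ample. Put
$$
e_i:=E\cdot L^{n-i}\cdot P^i\geq0,\qquad
e:=L^{n+1}-P^{n+1}=\Sigma_{i=0}^n\,e_i,\qquad Z:=L^n-P^n .
$$
The $1$-cycle $Z$ has nonnegative degree against every nef class, and
$L\cdot Z=e-e_n$.

\medskip\noindent
{\bf Theorem D:} {\em Under the assumptions above,}
$$
n!\,c(L,\fa)\;\geq\;\frac{e}{n+1}-\frac{K\cdot Z}{2}
-2n(n+2)\,\theta^2e-2(\varrho-1)\,d(L).
$$

\medskip
The rest of this section gives three ways of bounding colengths from below.
By (F), we can fix $j_0$ such that $\nu_*\OO_W(-jE)=\fa^j$ for $j\geq j_0$,
and such that $H:=j_0(L+P)$ satisfies
$$
H+N\text{ is acyclic on $W$ for every nef line bundle $N$.}
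\leqno{(2.3)}
$$

\medskip\noindent
{\bf Lemma 2.4.}
{\em Let $\cS_1\to\cS_2$ be a homomorphism such that
$\cS_1/\mathfrak b\cS_1\to\cS_2/\mathfrak b\cS_2$ is injective. Then
$c(\cS_2,\mathfrak b)\geq c(\cS_1,\mathfrak b)$. If in addition
$\cS_1\to\cS_2$ is injective with cokernel $\cS_3$, and $H^1(\cS_1)=0$, then
$$
c(\cS_2,\mathfrak b)\;\geq\;c(\cS_1,\mathfrak b)+c(\cS_3,\mathfrak b).
$$}

\noindent
{\em Proof}: Let $U_i$ be the image of $H^0(\cS_i)$ in
$H^0(\cS_i/\mathfrak b\cS_i)$. Then $U_1\to U_2$ is injective. In the second
case, $U_2\to U_3$ is surjective and vanishes on $U_1$. \qed

\medskip\noindent
{\bf Lemma 2.5.}
{\em Let $\cT$ be a coherent sheaf on $W$ on which the equation of $E$ is a
nonzerodivisor, with $\dim\operatorname{Supp}\cT|_E\leq\delta$. Assume that
$\cT\otimes P^x\otimes L^y$ is acyclic for all $x,y\geq0$. Then for all
integers $A\geq0$,
$$
\dim\frac{H^0(\cT\otimes L^A)}{H^0(\cT\otimes P^A)}
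\;\geq\;\binom{A}{\delta+1}\sum_{u+v=\delta}(P^u\cdot L^v\cdot\cT|_E).
$$}

\noindent
{\em Proof}: Put $\cS:=\cT|_E\otimes L$ and
$f(x,y):=\chi(\cS\otimes P^x\otimes L^y)$. The exact sequences
$$
0\to\cT\otimes P^{x+1}\otimes L^y\to\cT\otimes P^x\otimes L^{y+1}
\to\cS\otimes P^x\otimes L^y\to0
$$
show that $\cS\otimes P^x\otimes L^y$ is acyclic for $x,y\geq0$, and that
the left-hand side of the lemma equals $\Sigma_{x+y=A-1}f(x,y)$.

A general section of $P$ gives an injection $\cS\to\cS\otimes P$. Its
cokernel has the same acyclicity property as $\cS$, and its Hilbert
polynomial is $f(x+1,y)-f(x,y)$. The same applies to $L$. By iteration, all
the forward differences $f_{u,v}$ of $f$ at $(0,0)$ are nonnegative. For
$u+v=\delta$, they are the intersection numbers in the lemma. It remains to
use
$$
f(x,y)=\sum_{u,v}f_{u,v}\binom xu\binom yv,\qquad
\sum_{x+y=A-1}\binom xu\binom yv=\binom{A}{u+v+1}.\qed
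$$

\medskip\noindent
{\bf Lemma 2.6.}
{\em For all integers $x,j\geq0$, we have on $W$
$$
c(H+xP,\,\OO_W(-jE))\;\geq\;j\,e_n\binom xn .
$$}

\noindent
{\em Proof}: Let $W=W_0\supset W_1\supset\dots\supset W_n$ be cut out
successively by general members of $|P|$. We choose each member to avoid the
associated points of $W_u$, of $W_u\cap E$, and of the closed fiber of
$W_u$. Then $E$ restricts to a Cartier divisor on each $W_u$, and $W_n$ is
finite over $R'$. By (2.3), $H+xP$ is acyclic on $W_u$ for $x\geq u$. Let
$c_u(x)$ be the colength in question, computed on $W_u$. Then
$c_n(x)=je_n$, and Lemma 2.4 gives
$$
c_u(x)\;\geq\;c_u(x-1)+c_{u+1}(x),\qquad x\geq u+1.
$$
By descending induction on $u$, we get
$c_u(x)\geq je_n\binom{x-u}{n-u}$ for $x\geq u$. \qed

\section{Frobenius direct images}

In this section, $k$ has characteristic $p>0$. For a power $q$ of $p$, let
$F$ denote the absolute $q$-th power Frobenius morphism, and put
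$$
s:=\lceil\theta q\rceil,\qquad r:=q^{n+1},\qquad \cG_q:=F_*(L^{-s}).
$$
Since $Y$ is regular, $\cG_q$ is a vector bundle of rank $r$ on $Y$. Its
pullback to $Y'$ is denoted by the same symbol.

\medskip\noindent
{\bf Lemma 3.1.} {\em For $q\gg1$, the following hold on $Y$.

\smallskip\noindent
$(1)$ $\cG_q^\vee$ is globally generated, and $H^1(L\otimes\cG_q)=0$.

\smallskip\noindent
$(2)$ $r^{-1}c_1(\cG_q^\vee)=(s/q)L-(1-1/q)K/2$ in
$\operatorname{Pic}(Y)_{\mathbb Q}$.

\smallskip\noindent
$(3)$ There is an exact sequence of vector bundles
$$
0\to\mathcal P_n\to\mathcal P_{n-1}\to\dots\to\mathcal P_0\to\cG_q\to0
$$
where $\mathcal P_j$, $j<n$, is a direct sum of copies of
$B^{-(n+1)(j+2)}$.}

\medskip\noindent
{\em Proof}: We use Castelnuovo-Mumford regularity with respect to $B$ (see
\cite[\S1.8]{La}). Duality for $F$ gives
$\cG_q^\vee=F_*(K^{1-q}\otimes L^s)$. For $1\leq i\leq n$, the class
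$\theta L-K-iB$ is ample by (2.2). Hence by (F),
$$
H^i(\cG_q^\vee\otimes B^{-i})=H^i(K+sL-qK-iqB)=0,\qquad q\gg1 .
$$
Thus $\cG_q^\vee$ is $0$-regular, and so globally generated. Also
$H^1(L\otimes\cG_q)=H^1(L^{q-s})=0$ for $q\gg1$. This proves (1).

For a line bundle $N$, the norm formula reads
$c_1(F_*N)=(r/q)N+c_1(F_*\OO)$. Applying it to
$(F_*\OO)^\vee=F_*(K^{1-q})$, we get $c_1(F_*\OO)=r(1-1/q)K/2$. This
proves (2).

For $1\leq i\leq n$, the class $(2n+2-i)B-\theta L$ is ample. Hence, as
above, $\cG_q$ is $(2n+2)$-regular. Now let $\mathcal E$ be any $x$-regular
vector bundle, and let $\mathcal E'$ be the kernel of the surjection
$H^0(\mathcal E\otimes B^x)\otimes_RB^{-x}\to\mathcal E$. We claim that
$\mathcal E'$ is $(x+n+1)$-regular (cf.~\cite{Ar}). Indeed,
$H^1(\mathcal E'\otimes B^{x+n})=0$ because $H^1(B^n)=0$ and the
multiplication map onto $H^0(\mathcal E\otimes B^{x+n})$ is surjective. For
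$2\leq i\leq n$, the group $H^i(\mathcal E'\otimes B^{x+n+1-i})$ lies
between $H^{i-1}(\mathcal E\otimes B^{x+n+1-i})=0$ and a sum of copies of
$H^i(B^{n+1-i})=0$. By iterating this construction, we obtain (3). \qed

\medskip\noindent
{\bf Lemma 3.2.}
{\em Let $\cS$ be a coherent sheaf on $Y'$ such that $F^*\cS$ has no
$t$-torsion, and let $h$ be the rank of the $R'$-module
$H^0(F^*\cS\otimes L^{q-s})$. Then
$$
c(\cS\otimes L\otimes\cG_q,\,\fa)\;\geq\;
c(F^*\cS\otimes L^{q-s},\,\fa^q)-(\varrho-1)\,qh .
$$}

\noindent
{\em Proof}: Let $\cG_q'$ be the direct image of $L^{-s}$ under the
Frobenius morphism of $Y'$. By the projection formula and the inclusion
$\fa^{[q]}\subset\fa^q$,
$$
c(\cS\otimes L\otimes\cG'_q,\fa)=c(F^*\cS\otimes L^{q-s},\fa^{[q]})
\geq c(F^*\cS\otimes L^{q-s},\fa^q).
$$
This is the assertion when $R'=R$.

In general, the natural map $\cG_q\to\cG_q'$ is obtained by tensoring
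$F_*(L^{-s})$ over $F_*R$ with the map $F_*R\otimes_RR'\to F_*R'$. After
completion, we may assume $t=t'^{\varrho}$. Since $\varrho$ is prime to $q$,
the latter map is diagonal in the monomial bases, with entries
$t'^{\lfloor i\varrho/q\rfloor}$, $0\leq i<q$. Hence multiplication by
$t'^{\varrho-1}$ on $\cG_q'$ factors through $\cG_q$. The module
$U':=H^0(\cS\otimes L\otimes\cG_q')$ is free of rank $qh$ over $R'$, and
the image of $H^0(\cS\otimes L\otimes\cG_q)$ in it contains
$t'^{\varrho-1}U'$. Therefore
$$
c(\cS\otimes L\otimes\cG_q',\fa)\;\leq\;
c(\cS\otimes L\otimes\cG_q,\fa)+(\varrho-1)qh.\qed
$$

\section{Proof of Theorem D}

In Steps 1--3 we assume that $k$ has positive characteristic, and put
$a:=q-s$. All limits are taken with $\fa$ fixed.

\medskip\noindent
{\em Step $1$: The colength of $L\otimes\cG_q$.}
Put $A:=a-2j_0$. On $W$ we have the inclusions of line bundles
$$
aL-j_0E=H+AL\;\;\supset\;\;H+AP\;\;\supset\;\;H+AP-(s+j_0)E=aL-qE .
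$$
The sections of the first one lie in $H^0(Y',L^a)$, and
$H^0(Y',L^a\otimes\fa^q)=H^0(W,aL-qE)$. We apply Lemma 2.5, with $\cT=H$
and $\delta=n$, to the first inclusion, and Lemma 2.6 to the second. Then
$$
c(L^a,\fa^q)\;\geq\;\binom{A}{n+1}e+s\binom An e_n .
$$
Now $A/q\to1-\theta$ and $s/q\to\theta$. In Lemma 3.2 for $\cS=\OO$, we have
$n!\,h\leq q^nd(L)$ for $q\gg1$. Hence
$$
\liminf_{q\to\infty}\frac{n!\,c(L\otimes\cG_q,\fa)}{r}\geq
\frac{(1-\theta)^{n+1}e}{n+1}+\theta(1-\theta)^ne_n-(\varrho-1)d(L).
\leqno{(4.1)}
$$

\medskip\noindent
{\em Step $2$: The colength of the cokernel.}
Fix a large power $q_1$ of $p$, and put $\cG:=\cG_{q_1}$ and
$r_1:=q_1^{n+1}$. By Lemma 3.1 (1), general sections of $\cG^\vee$ give a
map $\alpha:\cG\to\OO^{\oplus r_1}$ on $Y'$ whose determinant is nonzero at
any prescribed finite set of points. We take this set to contain the
associated points of $Y'$, of its closed fiber and of $\OO_{Y'}/\fa$, as
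well as the images of the associated points of $W$ and $E$. Let $D$ be the
divisor of $\det\alpha$, and put $\cC:=\operatorname{Coker}\alpha$.

If $\det\alpha$ is a nonzerodivisor on a sheaf, then $\alpha$ remains
injective after tensoring with that sheaf. Hence by Lemma 2.4,
$$
r_1\,c(L,\fa)\;\geq\;c(L\otimes\cG,\fa)+c(L\otimes\cC,\fa).
\leqno{(4.2)}
$$
We claim that, for $\beta:=1-(n+2)\theta$,
$$
n!\,c(L\otimes\cC,\fa)\;\geq\;\beta^n\,D\cdot Z-(\varrho-1)\,r_1\,d(L).
\leqno{(4.3)}
$$

To prove this, let $q\gg q_1$ be a second power of $p$, to which $F$, $r$,
$s$, $a$ now refer. Choose a map $\cG_q\to\OO^{\oplus r}$ whose determinant
is a nonzerodivisor on $\cC/\fa\cC$. Then Lemma 2.4 gives
$$
r\,c(L\otimes\cC,\fa)\;\geq\;c(\cC\otimes L\otimes\cG_q,\fa).
\leqno{(4.4)}
$$
The map $F^*\alpha$ has determinant $(\det\alpha)^q$. By our choice of
$\alpha$, the sheaf $F^*\cC$ has no $t$-torsion, the sequence
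$$
0\to\nu^*F^*\cG\to\OO_W^{\oplus r_1}\to\nu^*F^*\cC\to0
\leqno{(4.5)}
$$
is exact, and it remains exact on $E$. In particular, the equation of $E$ is
a nonzerodivisor on $\nu^*F^*\cC$. Put
$$
g:=\lceil(n+1)\theta q\rceil,\qquad A:=a-2j_0-g,\qquad
\cT:=\nu^*F^*\cC\otimes\OO_W(H+gL).
$$
By (2.2), the line bundle $gL-q(n+1)(j+2)B$ is nef for $0\leq j<n$. Pull
back the resolution of $\cG$ in Lemma 3.1 (3) by $F\circ\nu$, and twist it
by $H+gL+xP+yL$, where $x,y\geq0$. It remains exact, and its terms of index
$j<n$ become acyclic by (2.3). Since cohomology vanishes in degrees $>n$, we
find that
$$
\nu^*F^*\cG\otimes\OO_W(H+gL+xP+yL)\ \text{ is acyclic.}
\leqno{(4.6)}
$$
By (4.5), $\cT\otimes P^x\otimes L^y$ is also acyclic. Moreover the support
of $\cT|_E$ has dimension at most $n-1$, and its cycle is $qD\cdot E$. Thus
Lemma 2.5 with $\delta=n-1$ gives
$$
\dim\frac{H^0(\cT\otimes L^A)}{H^0(\cT\otimes P^A)}
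\;\geq\;\binom An\,q\,D\cdot Z .
\leqno{(4.7)}
$$

Here $\cT\otimes L^A$ and $\cT\otimes P^A$ are the subsheaves of
$\nu^*F^*\cC\otimes L^a$ obtained by twisting with $-j_0E$ and
$-(j_0+A)E$, respectively. By (4.5) and (4.6), the module
$U:=H^0(Y',L^a\otimes\fa^{j_0})^{\oplus r_1}$ maps onto
$H^0(\cT\otimes L^A)$. Suppose that an element of $U$ gives a section of
$F^*\cC\otimes L^a$ vanishing modulo $\fa^q$. Since $q\geq j_0+A$, its
image lies in $H^0(\cT\otimes P^A)$. Hence
$c(F^*\cC\otimes L^a,\fa^q)$ is at least the left-hand side of (4.7).

The same surjection, restricted to the generic fiber, shows that
$n!\,h\leq r_1q^nd(L)$ in Lemma 3.2 for $\cS=\cC$ and $q\gg1$. Combining
that lemma with (4.4) and (4.7), we obtain
$$
q^{n+1}\,n!\,c(L\otimes\cC,\fa)\;\geq\;
n!\binom An q\,D\cdot Z-(\varrho-1)\,r_1q^{n+1}d(L).
$$
Since $A/q\to\beta$, the claim (4.3) follows.

\medskip\noindent
{\em Step $3$: Conclusion.}
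Divide (4.2) by $r_1$, and let $q_1\to\infty$. By Lemma 3.1 (2),
$D\cdot Z/r_1$ tends to
$$
z\;:=\;(\theta L-K/2)\cdot Z\;=\;\theta(e-e_n)-K\cdot Z/2 .
$$
By (2.2), both $\theta L-K/2$ and $\theta L+K/2$ are ample, so that
$0\leq z\leq2\theta(e-e_n)$. Hence (4.1) and (4.3) give
\begin{align*}
&n!\,c(L,\fa)+2(\varrho-1)d(L)\\
&\quad\geq\;\frac{(1-\theta)^{n+1}e}{n+1}+\theta(1-\theta)^ne_n+\beta^nz\\
&\quad\geq\;\frac{e}{n+1}-\theta e+\theta e_n-n\theta^2e_n
+z-2n(n+2)\theta^2(e-e_n)\\
&\quad\geq\;\frac{e}{n+1}-\frac{K\cdot Z}{2}-2n(n+2)\theta^2e ,
\end{align*}
as required.

\medskip\noindent
{\em Step $4$: Characteristic zero.}
Spread out the two pointed curves, together with $Y$, $B$, $L$, $\fa$ and
$W$, over a finitely generated subring of $k$. By generic flatness and base
change, we can localize this ring so that the following are preserved at
every closed point: smoothness, ampleness, global generation, the finitely
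many conditions (2.1), the formation of the blow-up, and the numbers
$\varrho$, $c(L,\fa)$, $e$, $K\cdot Z$, $d(L)$. We may also invert
$\varrho$. The inequality over the algebraic closure of a residue field then
gives the inequality over $k$. \qed

\section{Proof of Theorem A and Corollary B}

Let $M$ and $m$ be as in Theorem A, and write $K$ for $K_M$. Put
$$
m_0:=(n^2+n+4)/2,\qquad B:=m_0K,\qquad L:=mK,
$$
so that $3\leq m_0\leq(n+2)^2/2$. By Angehrn-Siu \cite{AS}, $B$ is globally
generated. Hence $K+(n+2)B+N$ is very ample for every nef line bundle $N$
\cite[Examples 1.8.22--23]{La}, and in particular $L$ is very ample. We
first estimate $N_m$ uniformly in $M$.

\medskip\noindent
{\bf Lemma 5.1.} {\em We have
$$
\frac{n!\,N_m}{d(m)}\;\leq\;\lambda:=1-\frac{n}{2m}+\frac{(n+2)^8}{2m^2}
\;\leq\;1 .
$$}

\noindent
{\em Proof}: Let $M_j$ be the smooth intersection of $j$ general members of
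$|B|$, so that $K_{M_j}=(1+jm_0)K$. By Kodaira vanishing, the $j$-th forward
difference of the polynomial $y\mapsto\chi(2K+yB)$ at $y=0$ is
$p_j:=h^0(M_j,(2+jm_0)K)$. Hence
$$
N_m=\sum_{j=0}^np_j\binom yj,\qquad y:=\frac{m-2}{m_0}\geq n .
$$
Here $p_n=B^n$, and Riemann-Roch on the curve $M_{n-1}$ gives
$$
p_{n-1}=\Bigl(\frac{n-1}{2}+\frac{3}{2m_0}\Bigr)B^n .
$$
For integers $b\geq0$ and $x<(b+1)m_0$, we have $h^0(M_j,(x-(b+1)m_0)K)=0$
if $j<n$. Therefore
$$
h^0(M_j,xK)\;\leq\;\Sigma_{i=0}^b\,h^0(M_{j+1},(x-im_0)K),
$$
and descending induction on $j$ yields
$h^0(M_j,xK)\leq\binom{b+n-j}{n-j}B^n$. Taking $b=j$, we get
$p_j\leq\binom njB^n$.

Put $\mu:=m/m_0\geq n^2$ and $u:=(n-1)/2+2/m_0\leq n$. Then
$d(m)=\mu^nB^n$ and $0\leq\binom yj\leq\mu^j/j!$. The arithmetic-geometric
mean inequality gives $n!\binom yn\leq(\mu-u)^n$. It follows that
\begin{align*}
\frac{n!\,N_m}{d(m)}
&\leq\Bigl(1-\frac u\mu\Bigr)^n
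+\frac n\mu\Bigl(\frac{n-1}{2}+\frac{3}{2m_0}\Bigr)
+\sum_{i\geq2}\frac{1}{i!}\Bigl(\frac{n^2}{\mu}\Bigr)^i\\
&\leq1-\frac{n}{2m}+\frac{2n^4}{\mu^2}.
\end{align*}
Finally, $2n^4m_0^2\leq(n+2)^8/2$. \qed

\medskip\noindent
{\em Proof of Theorem A}:
Let $\sigma_1,\dots,\sigma_{N_m}$ be a basis for $V_m$, and let $w_i$ be
integers, not all zero, with $\min_i w_i=0$. Let $R=R'$ be the germ of
$\mathbb A^1$ at the origin, and put $Y:=M\times\operatorname{Spec}R$. Let
$\fa$ be the ideal such that $L\otimes\fa$ is generated by the sections
$t^{w_i}\sigma_i$. By Mumford's criterion \cite[Theorem 2.9]{Mu},
Chow-stability is equivalent to the inequality
$$
\frac{\Sigma_i\,w_i}{N_m}\;>\;\frac{e}{(n+1)\,d(m)}
\leqno{(5.2)}
$$
for all such data. This is clear if $e=0$, so assume $e>0$.

Put $\theta:=(n+3/2)m_0/m\leq(n+2)^3/(2m)$. Then (2.2) holds, and (2.1)
follows from Kodaira vanishing. Since $\fa$ is trivial at the generic point
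of the closed fiber, we have $e_0=0$. By (Z),
$$
e_{i+1}-e_i=-E^2\cdot L^{n-1-i}\cdot P^i\;\geq\;0 .
$$
Hence $e\leq ne_n$, and
$$
K\cdot Z=(e-e_n)/m\;\leq\;(1-1/n)\,e/m .
$$
Since $\Sigma_iw_i\geq c(L,\fa)$, Theorem D gives
\begin{align*}
\frac{(n+1)!\,\Sigma_iw_i}{e}
&\geq1-\frac{n}{2m}+\frac{1}{2mn}-\frac{n(n+1)(n+2)^7}{2m^2}\\
&\geq\lambda+\frac{1}{2mn}-\frac{(n+2)^9}{2m^2}
\;\geq\;\lambda+\frac{1}{n(n+2)m},
\end{align*}
where the last step uses $m\geq(n+2)^{10}$. By Lemma 5.1, we conclude that
$$
\frac{\Sigma_i\,w_i}{N_m}\;\geq\;
\Bigl(1+\frac{1}{n(n+2)m}\Bigr)\frac{e}{(n+1)\,d(m)} ,
$$
which proves (5.2). \qed

\medskip\noindent
{\em Proof of Corollary B}: By Zhang \cite{Zh}, a Chow-stable smooth
subvariety of $\mathbb P^*(V_m)$ admits a balanced metric. This is also the
case of the trivial torus in \cite[Theorem C]{Ma}. \qed

\section{The asymptotic behavior of semistable limits}

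In this section we prove Theorem C. Theorem A applies to the generic fiber
$M$, because an algebraic closure of its field of definition is isomorphic
to $\mathbb C$. Write $\Lambda$, $\varrho$, $G$ for $\Lambda_m$,
$\varrho_m$, $G_m$, and put
$$
Q:=\cK-G,\qquad a_i:=a_i(\Lambda),\qquad
\bar a:=\frac{a_0+\dots+a_n}{n+1},\qquad I:=I(\Lambda).
$$
Semistability and $I$ are unchanged if we rescale $\Lambda$ or extend $R'$.
Since $Q$ is nef, (Z) gives $a_0\leq a_1\leq\dots\leq a_n$. Hence
$$
a_n-\bar a\;\geq\;I/(n+1),\qquad \bar a\;\leq\;a_0+I .
\leqno{(6.1)}
$$
Put $\Lambda_0:=H^0(\cM,m\cK)\otimes R'$, and let $[\Lambda_0:\Lambda]$
denote the relative index of the two lattices. This is
$\dim\Lambda_0/\Lambda$ when $\Lambda\subset\Lambda_0$.

\medskip\noindent
{\em Step $1$: An upper bound for the index.}
View the Chow form $\hat M_m$ as the resultant of $n+1$ sections of $mK_M$.
Let $\ord_\Lambda\hat M_m$ be its least valuation on tuples of elements of
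$\Lambda$. The identification of the Chow form with the Deligne pairing
\cite[\S1]{Zh} gives
$$
\ord_\Lambda\hat M_m-\ord_{\Lambda_0}\hat M_m
=m^{n+1}(\cK^{n+1}-Q^{n+1})=(n+1)\,d(m)\,\varrho\,m\bar a .
$$
Since $\Lambda$ is semistable, some homogeneous
$\operatorname{SL}$-invariant polynomial takes a unit value on the primitive
multiple of $\hat M_m$. Hence $\Lambda$ maximizes the order of $\hat M_m$
among lattices with the same determinant. After extending $R'$, we can
rescale $\Lambda$ to have the determinant of $\Lambda_0$, and then
$\bar a\geq0$. Thus
$$
[\Lambda_0:\Lambda]\;\leq\;\varrho\,N_m\,m\,\bar a .
\leqno{(6.2)}
$$
Both sides change by $N_m$ when $\Lambda$ is replaced by $t'\Lambda$, so
(6.2) holds for every scaling.

\medskip\noindent
{\em Step $2$: Normalization.}
We show that $\Lambda$ can be scaled so that $\Lambda\subset\Lambda_0$ and
$0\leq a_0\leq C$, with $C$ depending only on $\cM$. Choose the scaling with
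$\Lambda\subset\Lambda_0$ and $\Lambda\not\subset t'\Lambda_0$. The fiber
$\cM_0$ is reduced, so some $\sigma\in\Lambda$ does not vanish identically
on one of its components $X_j$. Since
$$
\varrho\,K_M^n\,a_0=\Sigma_j\,\ord_{X_j}(G)\,(\cK^n\cdot X_j),\qquad
0\leq m\ord_{X_j}(G)\leq\ord_{X_j}\sigma ,
$$
it suffices to prove $\ord_{X_j}\sigma\leq Cm\varrho$ for all $j$.

Pass to the completions of $R$ and $R'$. The product $\tau$ of the Galois
conjugates of $\sigma$ is a section of $m\varrho\cK$ defined over the
completion of $R$. Its order along $X_j$ equals the order of $\sigma$ along
$X_j$ over $R'$. Take a fixed resolution of $\cM$, with an ample class $A$
and connected closed fiber $\Sigma\, b_iY_i$. Put
$x_i:=b_i^{-1}\ord_{Y_i}\tau\geq0$. The horizontal part of the divisor of
$\tau$ is effective, so that
$$
\Sigma_{i\neq j}\,(x_i-x_j)\,b_i\,Y_i\cdot Y_j\cdot A^{n-1}
\;\leq\;m\varrho\,\cK\cdot Y_j\cdot A^{n-1}.
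$$
Hence $x_i\leq C(m\varrho+x_j)$ whenever $Y_i$ meets $Y_j$. Since one of the
$x_i$ is zero, the required bound follows by connectedness.

\medskip\noindent
{\em Step $3$: A lower bound for the index.}
Fix an integer $\ell\geq1$ and an extension $R\subset R_\ell$ of ramification
index $\ell$. We may assume that $R'$ contains $R_\ell$. Below, $C_\ell$
denotes constants depending on $\cM$ and $\ell$, but not on $m$, $R'$ or
$\Lambda$.

The family $\cM_\ell:=\cM\otimes R_\ell$ is again stable. Its generic fiber
is smooth, and its closed fiber is a log canonical Cartier divisor. Hence
$\cM_\ell$ has canonical, and therefore rational, singularities. Choose a
projective resolution $Y\to\cM_\ell$, isomorphic over the generic fiber,
with an effective exceptional $\mathbb Q$-divisor $G_0$ such that
$\cK-G_0$ is ample. Then $K_Y=\cK+\Delta$, with $\Delta$ effective and
exceptional.

Let $B:=m_1(\cK-G_0)$ be a fixed multiple which is very ample, satisfies
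(2.1), and makes $B\pm K_Y$ ample. Put
$$
L:=m\cK-\lceil mG_0\rceil,\qquad \theta:=(n+3/2)\,m_1/m .
$$
For $m\gg1$, the line bundle $L$ is very ample, and (2.2) holds. Moreover
$L$ and $m\cK$ are acyclic on $Y$. Thus Riemann-Roch for the sheaf
$m\cK|_{\lceil mG_0\rceil}$ computes the index of
$\Lambda_L:=H^0(Y,L)\otimes R'$ in $\Lambda_0$. With intersection numbers
taken after base change to $R'$, we get
$$
n!\,[\Lambda_0:\Lambda_L]\geq\frac{(m\cK)^{n+1}-L^{n+1}}{n+1}
-\frac{K_Y\cdot((m\cK)^n-L^n)}{2}-C_\ell\,\varrho\,m^{n-1}.
\leqno{(6.3)}
$$

Choose an integer $b$ with $b\operatorname{div}(t)\geq G_0$, where $t$ is
the uniformizer of $R$. Multiplying the lattice of Step 2 by $t^{bm}$, we
arrange that
$$
\Lambda\subset\Lambda_L,\qquad 0\leq a_0\leq C_\ell .
$$
Let $\fa$ be the ideal on $Y\otimes_{R_\ell}R'$ such that $\Lambda$
generates $L\otimes\fa$. In the notation of Section 2, we have $P=mQ$ and
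$c(L,\fa)\leq[\Lambda_L:\Lambda]$, and also
$$
e\;\leq\;(m\cK)^{n+1}-P^{n+1}\;=\;(n+1)\,d(m)\,\varrho\,m\bar a .
$$
We apply Theorem D to the extension $R_\ell\subset R'$, whose ramification
index is $\varrho/\ell$. Adding (6.3) to the result, we obtain
$$
\frac{n!\,[\Lambda_0:\Lambda]}{\varrho\,d(m)}\;\geq\;
m\bar a-\frac{K_Y\cdot(\cK^n-Q^n)}{2\varrho K_M^n}
-\frac{C_\ell(1+\bar a)}{m}-\frac2\ell .
\leqno{(6.4)}
$$
Since $\Delta\cdot\cK^n=0$ and $\Delta\cdot Q^n\geq0$,
$$
K_Y\cdot(\cK^n-Q^n)\;\leq\;\cK\cdot(\cK^n-Q^n)
\;=\;\varrho\,K_M^n\,\{(n+1)\bar a-a_n\}.
\leqno{(6.5)}
$$

\medskip\noindent
{\em Proof of $(1.2)$}:
By (6.2) and Lemma 5.1, the left-hand side of (6.4) is at most
$m\bar a-n\bar a/2+C\bar a/m$. Together with (6.5), this gives
$$
\frac{a_n-\bar a}{2}\;\leq\;\frac{C_\ell(1+\bar a)}{m}+\frac2\ell .
$$
In view of (6.1) and $a_0\leq C_\ell$, we have
$$
\frac{I}{2(n+1)}\;\leq\;\frac{C_\ell(1+I)}{m}+\frac2\ell .
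$$
Hence $\limsup_{m\to\infty}I(\Lambda_m)\leq4(n+1)/\ell$. Since $\ell$ is
arbitrary, (1.2) follows.

\medskip\noindent
{\em Proof of $(1.3)$}:
Adding a multiple of the closed fiber to $D$ changes both sides of (1.3) by
the same number. We may therefore assume
$0\leq D\leq b\operatorname{div}(t)$ for some $b$. On the model carrying
$D$, choose an ample $A$ such that $A+D$ is nef. For the products
$\Omega_i:=\cK^{n-1-i}\cdot Q^i$, $0\leq i<n$, we have
$$
-D^2\cdot\Omega_i\;\leq\;D\cdot A\cdot\Omega_i
\;\leq\;b\operatorname{div}(t)\cdot A\cdot\Omega_i\;=\;C_D\,\varrho ,
$$
where $C_D$ is independent of $m$. On the other hand,
$$
-G^2\cdot\Omega_i=\varrho\,K_M^n\,(a_{i+1}-a_i)\;\leq\;\varrho\,K_M^n\,I .
$$
The Cauchy-Schwarz inequality for the form in (Z) now gives
$$
\varrho^{-1}\,|D\cdot(\cK^n-Q^n)|\;\leq\;
\varrho^{-1}\,\Sigma_{i=0}^{n-1}\,|D\cdot G\cdot\Omega_i|
\;\leq\;n\,(C_DK_M^n\,I)^{1/2},
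$$
and the right-hand side tends to zero by (1.2). This completes the proof of
Theorem C. \qed

\end{document}
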